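\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\BH}{\mathbb B(\mathcal H)}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Invariant subspaces for paranormal operators]
{Invariant subspaces for paranormal operators and their roots}
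\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every paranormal operator on a complex Hilbert space of dimension at least two has a nontrivial closed invariant subspace. More generally, this holds for every operator $T$ such that $p(T)$ is paranormal for some nonconstant polynomial $p$. No condition is placed on the spectrum. We also show that $S+K$ has a nontrivial invariant subspace whenever $K$ is Hilbert--Schmidt and $S$ is either hyponormal and not normal, or has a trace-class self-commutator and a nonzero principal function. The proofs rest on a decomposition of paranormal operators, an expression of the principal function as an average of Fredholm indices, and an invariant subspace theorem for operators that admit a compact intertwiner into a normal operator.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\cH$ is a complex Hilbert space of dimension at least two, and $\BH$ is the algebra of bounded operators on it. An operator is \emph{intransitive} if it leaves invariant a closed subspace other than $\{0\}$ and $\cH$. On a nonseparable space every operator is intransitive, so we assume that $\cH$ is separable. We write $|T|=(T^*T)^{1/2}$, $[S,T]=ST-TS$ and $(e\otimes f)x=\langle x,f\rangle e$. The Hilbert--Schmidt norm is $\|\cdot\|_2$, planar Lebesgue measure is $m_2$, and $M_\varphi$ is multiplication by $\varphi$.

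An operator $T$ is \emph{quasinormal} if it commutes with $T^*T$, \emph{subnormal} if it has a normal extension, \emph{hyponormal} if $[T^*,T]\ge0$, and \emph{of class A} if $|T^2|\ge|T|^2$. Following Istr\u a\c tescu \cite{Ist} and Furuta \cite{Fur}, we consider the \emph{paranormal} operators, defined by
\[
\|Tx\|^2\le\|T^2x\|\,\|x\|,\qquad x\in\cH.
\]
These classes form the chain
\begin{equation}\label{chain}
\text{normal}\subsetneq\text{quasinormal}\subsetneq\text{subnormal}\subsetneq\text{hyponormal}\subsetneq\text{class A}\subsetneq\text{paranormal}.
\end{equation}

Much of the work on these classes asks how far along \eqref{chain} a given property of normal operators survives. For the root problem it survives to the end. Stampfli \cite{Sta} showed that a hyponormal operator with a normal power is normal, and Ando \cite{Ando} did the same for paranormal operators. For quasinormal powers, Pietrzycki and Stochel \cite{PS} reached class A, and Zhou and Yang recently took the last step.

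\begin{theorem}[\cite{ZY}]
A paranormal operator with a quasinormal power is quasinormal.
\end{theorem}

The existence of invariant subspaces has been much harder to carry along the chain. S.~Brown \cite{Br78} proved that subnormal operators are intransitive. Berger \cite{Ber} proved that sufficiently high powers of a hyponormal operator are intransitive. Brown later treated hyponormal operators with thick spectrum. In his theorem, $R(\sigma)$ is the uniform closure on $\sigma$ of the rational functions with poles off $\sigma$.

\begin{theorem}[\cite{Br87}]
If $T$ is hyponormal and $R(\sigma(T))\ne C(\sigma(T))$, then $T$ is intransitive.
\end{theorem}

M\"uller and Tomilov \cite{MT} obtained the same conclusion when $\sigma(T)$ contains the boundary of its convex hull. In another direction, Guo, Jiang, Wang and Zhu showed that the subnormal theorem is stable under perturbation.

\begin{theorem}[{\cite{GJWZ}}]\label{gjwz}
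If $S$ is subnormal and $K$ is of trace class, then $S+K$ is intransitive.
\end{theorem}

Square roots of perturbed subnormal operators are studied in \cite{Sq}. These results lead to two questions.

\begin{question}\label{q1}
Is every paranormal operator intransitive? Is $T$ intransitive whenever some power $T^n$, $n\ge1$, is paranormal?
\end{question}

\begin{question}\label{q2}
Let $S$ be hyponormal and not normal, and let $K$ be Hilbert--Schmidt. Is $S+K$ intransitive?
\end{question}

We answer both questions affirmatively, in Theorems \ref{main} and \ref{hyp} respectively. The link between them is Proposition \ref{dec}: every paranormal operator can be written as $S+K$ with $K^*K\le[S^*,S]$. In the presence of a cyclic vector this forces $K$ to be Hilbert--Schmidt and $S$ to be \emph{almost normal}, that is, to have a trace-class self-commutator. An invariant subspace of $S$ need not be invariant under $S+K$, so we need a construction that is stable under Hilbert--Schmidt perturbations. Theorem \ref{an} provides one for every almost normal operator whose principal function is not zero.

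Section 2 shows that an operator is intransitive if a nonzero compact operator intertwines it with a normal operator. Section 3 expresses the principal function as an average of Fredholm indices and uses this to construct such an intertwiner. Section 4 contains the decomposition of paranormal operators and the answers to the two questions. Apart from textbook facts, the proofs use only the Helton--Howe--Carey--Pincus trace formula and the operator Fej\'er--Riesz theorem, both stated below.

\section{Compact intertwiners and invariant subspaces}

We shall construct nonzero vectors $x,y$ with $\langle T^kx,y\rangle=0$ for all $k\ge0$ by successive corrections. This plan goes back to Brown \cite{Br78}. Here the corrections are random sums of the pieces supplied by the first lemma. The use of separation and Khintchine's inequality in its proof is familiar from Maurey's factorization theory \cite{Mau}.

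\begin{lemma}\label{piece}
Suppose that $T^*$ has no eigenvalues. Let $(\Omega,\mu)$ be a finite measure space, $\varphi\in L^\infty(\mu)$, and $X:\cH\to L^2(\mu)$ a compact operator such that $XT=M_\varphi X$ and $Xx=1$ for some $x\in\cH$. Let $\cH_1$ be a closed subspace of finite codimension with $\|X|_{\cH_1}\|\le1$.

Then for every $\varepsilon>0$ and every $E\subseteq\Omega$ of positive measure there are $w\in\cH_1$ and $0\le\kappa\in L^\infty(\mu)$, vanishing off $E$, such that $m=\int\kappa\,d\mu$ lies in $(0,\varepsilon]$ and
\begin{gather}
\int|Xu|\,\kappa\,d\mu\le\sqrt{2m}\,\|u\|,\qquad u\in\cH,\label{p1}\\
\|w\|^2\le m,\qquad\int|Xw|^2\kappa\,d\mu\le m,\qquad\re\int(Xw)\,\kappa\,d\mu\ge\frac m8.\label{p2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\{f_i\}$ be an orthonormal basis of $\cH_1^\perp$. Shrinking $E$ and $\varepsilon$, we may assume that $\sum_i|Xf_i|^2\le1/\varepsilon$ on $E$. Call a bounded function $\kappa\ge0$ that vanishes off $E$ \emph{admissible} if
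\[
\int|Xu|^2\kappa\,d\mu\le\|u\|^2,\qquad u\in\cH_1.
\]
An admissible $\kappa$ of mass $m\le\varepsilon$ satisfies \eqref{p1}. Indeed, for $u=u_1+u_2\in\cH_1\oplus\cH_1^\perp$ the integral in \eqref{p1} is at most $\sqrt m\|u_1\|+m\varepsilon^{-1/2}\|u_2\|$.

For $E'\subseteq E$ let $a(E')$ be the supremum of the masses of the admissible functions vanishing off $E'$. Then $a(E')\ge\mu(E')$. Take $\lambda$ in the essential range of $\varphi|_E$ and put $E_n=E\cap\{|\varphi-\lambda|<1/n\}$.

We claim that $a(E_n)\le\varepsilon$ for some $n$. Otherwise each $E_n$ carries an admissible $\kappa_n$ of mass exactly $\varepsilon$. By \eqref{p1} the functionals $\ell_n(u)=\varepsilon^{-1}\int(Xu)\kappa_n\,d\mu$ are uniformly bounded and $\ell_n((T-\lambda)u)\to0$ for every $u$. Also $\ell_n(x)=1$. A weak cluster point is a nonzero functional annihilating $\ran(T-\lambda)$, contrary to the hypothesis on $T^*$. Replacing $E$ by a suitable $E_n$, we may therefore assume that $a=a(E)\in(0,\varepsilon]$.

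For a bounded probability density $\kappa$ on $E$, let $B_\kappa$ be the compression of $X^*M_\kappa X$ to $\cH_1$. These positive compact operators form a convex set, and $\|B_\kappa\|\ge1/a$ by the definition of $a$. Separate this set from the open ball of radius $1/a$ in the real space of compact self-adjoint operators. We obtain a self-adjoint $\rho$ of trace norm one with $\tr(\rho B_\kappa)\ge1/a$ for all $\kappa$. Write its positive part as $\sum_ju_j\otimes u_j$, where the $u_j\in\cH_1$ are orthogonal and $\sum_j\|u_j\|^2\le1$. Then $\int\sum_j|Xu_j|^2\kappa\,d\mu\ge1/a$ for all $\kappa$, so
\[
\sum_j|Xu_j|^2\ge\frac1a\quad\text{a.e. on }E.
\]

Choose an admissible $\kappa_0$ of mass greater than $9a/10$. For independent random signs, Khintchine's inequality gives
\[
\liminf_{N\to\infty}\EE\int\Big|\sum_{j\le N}\pm Xu_j\Big|\kappa_0\,d\mu
\ge\int\Big(\frac13\sum_j|Xu_j|^2\Big)^{1/2}\kappa_0\,d\mu>\frac{\sqrt a}2.
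\]
Hence some $u\in\cH_1$ with $\|u\|\le1$ satisfies $\int|Xu|\kappa_0\,d\mu\ge\sqrt a/2$. Since $|\zeta|\le\sum_{k=0}^3(\re i^k\zeta)_+$, we can multiply $u$ by a power of $i$ so that $\int(\re Xu)_+\kappa_0\,d\mu\ge\sqrt a/8$. The function $\kappa=\kappa_0\chi_{\{\re Xu>0\}}$ is admissible and has mass $m\in(0,a]$. The vector $w=\sqrt m\,u$ satisfies \eqref{p2}.
\end{proof}

Now let $\nu$ be a finite measure, $\varphi\in L^\infty(\nu)$, and $\Gamma:\cH\to L^2(\nu)$ a compact operator with $\Gamma T=M_\varphi\Gamma$. For $x\in\cH$ and $h\in L^2(\nu)$ put
\[
\cE(x,h)=\int|\Gamma x|\,|h|\,d\nu.
\]
Since $\Gamma T^k=M_\varphi^k\Gamma$, we have
\begin{equation}\label{err}
|\langle T^kx,\Gamma^*h\rangle|\le\|\varphi\|_\infty^k\,\cE(x,h),\qquad k\ge0.
\end{equation}
The next lemma reduces $\cE$ by a fixed factor.

\begin{lemma}\label{step}
Suppose that $T^*$ has no eigenvalues, and put $c=2^{-13}$. For all $x\in\cH$ and $h\in L^2(\nu)$ there are $x'\in\cH$ and $h'\in L^2(\nu)$ with
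\begin{equation}\label{stepineq}
\cE(x',h')+c\big(\|x'-x\|^2+\|\Gamma^*(h'-h)\|^2\big)\le(1-c)\,\cE(x,h).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $e=\cE(x,h)>0$. For $\delta>0$ let
\[
\Omega=\{|\Gamma x|\ge\delta,\ 0<|h|\le1/\delta\},\qquad d\mu=|\Gamma x|\,|h|\,d\nu\ \text{ on }\Omega.
\]
Fix $\delta$ with $\mu(\Omega)\ge e/2$. Define $X:\cH\to L^2(\mu)$ by $Xu=\Gamma u/\Gamma x$. Then $\|Xu\|\le\delta^{-1}\|\Gamma u\|$, so $X$ is compact. Also $XT=M_\varphi X$ and $Xx=1$. Choose a closed subspace $\cH_1$ of finite codimension with
\begin{equation}\label{tail}
\|\Gamma|_{\cH_1}\|\le\min\Big\{\delta,\frac{\sqrt e}{100\|h\|}\Big\}.
\end{equation}
Lemma \ref{piece} then applies. Call $\kappa$ a \emph{piece} if it is bounded, nonnegative, of positive mass, and satisfies \eqref{p1} and \eqref{p2} for some $w\in\cH_1$.

Choose successively pieces $\kappa_j$, with masses $m_j$ and vectors $w_j$, and numbers $t_j\in(0,\frac12]$, subject to $\sum_{i\le j}t_i\kappa_i\le1$. At each stage make $t_jm_j$ at least half of the supremum of its possible values, and stop if the sum equals $1$ a.e. We claim that $\sum_jt_j\kappa_j=1$ a.e. on $\Omega$. If the sum were less than $1-\gamma$ on a set of positive measure, with $\gamma>0$, Lemma \ref{piece} would give a piece $\kappa$ on that set and a $t\in(0,\frac12]$ with $t\kappa\le\gamma$. This pair would be available at every stage, which is incompatible with $\sum_jt_jm_j\le\mu(\Omega)$.

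We can thus keep finitely many indices so that
\[
\sum_jt_j\kappa_j\le1,\qquad\sigma:=\sum_jt_j(1-t_j)m_j\ge\frac e8.
\]
Let $\eta_j$ be independent random variables, equal to $1-t_j$ with probability $t_j$ and to $-t_j$ otherwise. Then $\EE\eta_j=0$, $\EE\eta_j^2=t_j(1-t_j)$ and $0\le\EE\eta_j^3\le\EE\eta_j^2$. Extend $\kappa_j$ by zero off $\Omega$ and put
\[
\psi=1+\sum_j\eta_j\kappa_j\ge0,\qquad w=\sum_j\eta_jw_j,\qquad h'=\psi h,\qquad x'=x-\frac w{16}.
\]
By \eqref{p1}, $\|\Gamma^*(\kappa_jh)\|^2\le2m_j$. Independence and \eqref{p2} now give
\begin{gather*}
\EE\|w\|^2\le\sigma,\qquad\EE\|\Gamma^*(h'-h)\|^2\le2\sigma,\qquad\EE\int\psi\,d\mu=\mu(\Omega),\\
\EE\re\int(Xw)\psi\,d\mu=\sum_j\EE\eta_j^2\,\re\int(Xw_j)\kappa_j\,d\mu\ge\frac\sigma8,\\
\EE\int|Xw|^2\psi\,d\mu=\sum_j\EE\eta_j^2\int|Xw_j|^2d\mu+\sum_j\EE\eta_j^3\int|Xw_j|^2\kappa_j\,d\mu\le2\sigma.
\end{gather*}
From $|1-\zeta|\le1-\re\zeta+\frac12|\zeta|^2$ it follows that
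\[
\EE\int_\Omega|\Gamma x'||h'|\,d\nu=\EE\int\Big|1-\frac{Xw}{16}\Big|\psi\,d\mu\le\mu(\Omega)-\frac\sigma{128}+\frac\sigma{256}.
\]
Off $\Omega$ we have $h'=h$, so \eqref{tail} and $e\le8\sigma$ yield
\[
\EE\int_{\Omega^c}|\Gamma x'||h'|\,d\nu\le e-\mu(\Omega)+\frac{\sqrt{e\sigma}}{1600}\le e-\mu(\Omega)+\frac\sigma{512}.
\]
The expectation of the left side of \eqref{stepineq} is therefore at most
\[
e-\frac{\sigma}{512}+3c\sigma=e-13c\sigma\le(1-c)e.
\]
Hence some outcome satisfies \eqref{stepineq}.
\end{proof}

\begin{theorem}\label{cpt}
Let $T\in\BH$. Suppose that there are a finite measure $\nu$, a function $\varphi\in L^\infty(\nu)$ and a nonzero compact operator $\Gamma:\cH\to L^2(\nu)$ with $\Gamma T=M_\varphi\Gamma$. Then $T$ is intransitive.
\end{theorem}

\begin{proof}
We may assume that $T^*$ has no eigenvalues. Take a unit vector $x_0$ with $\Gamma x_0\ne0$. Apply Lemma \ref{piece} on $\Omega=\{\Gamma x_0\ne0\}$, with $d\mu=|\Gamma x_0|^2d\nu$ and $Xu=\Gamma u/\Gamma x_0$. For the resulting $\kappa$, $m$ and $w$, the function $h=\kappa\,\Gamma x_0$ satisfies $\cE(x_0,h)=m$ and $\re\langle w,\Gamma^*h\rangle\ge m/8$. Hence $\|\Gamma^*h\|\ge\sqrt m/8$. For $h_0=h/\|\Gamma^*h\|$ we obtain
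\[
\|x_0\|=\|\Gamma^*h_0\|=1,\qquad e_0:=\cE(x_0,h_0)\le8\sqrt m.
\]
Thus $e_0$ can be made as small as we wish.

Starting from $(x_0,h_0)$, Lemma \ref{step} produces pairs $(x_n,h_n)$ with $\cE(x_n,h_n)\le(1-c)^ne_0$ and
\[
\|x_{n+1}-x_n\|^2+\|\Gamma^*h_{n+1}-\Gamma^*h_n\|^2\le c^{-1}(1-c)^ne_0.
\]
Therefore $x_n\to x$ and $\Gamma^*h_n\to y$ in norm, and both limits are nonzero if $e_0$ is small enough. By \eqref{err}, $\langle T^kx,y\rangle=0$ for all $k\ge0$. The closed span of the vectors $T^kx$ is a nontrivial invariant subspace.
\end{proof}

The hypothesis of Theorem \ref{cpt} passes to roots.

\begin{corollary}\label{roots}
Let $p$ be a nonconstant polynomial and $F\subset\CC$ a bounded Borel set. If there is a nonzero compact operator $\Gamma:\cH\to L^2(F,m_2)$ with $\Gamma p(T)=M_z\Gamma$, then $T$ is intransitive.
\end{corollary}

\begin{proof}
Write $p(t)-z=a\prod_{k=1}^d(t-\lambda_k(z))$, where the $\lambda_k$ are bounded Borel functions on $F$. Put $\Gamma_0=\Gamma$ and $\Gamma_k=\Gamma_{k-1}T-M_{\lambda_k}\Gamma_{k-1}$. These operators are compact, and $a\Gamma_d=\Gamma p(T)-M_z\Gamma=0$. If $k$ is the first index with $\Gamma_k=0$, then Theorem \ref{cpt} applies to $\Gamma_{k-1}$ and $\varphi=\lambda_k$.
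\end{proof}

\section{Hilbert--Schmidt perturbations of almost normal operators}

In this section $S$ is almost normal, $K$ is Hilbert--Schmidt, and $S_z=S-z$. We recall the trace formula of Helton and Howe \cite{HH} in the form due to Carey and Pincus \cite{CP}.

\begin{theorem}[\cite{HH,CP}]\label{hh}
There is a real, compactly supported function $g_S\in L^1(m_2)$, called the principal function of $S$, such that
\[
\tr[p(S,S^*),q(S,S^*)]=\frac1\pi\int(\bar\partial p\,\partial q-\partial p\,\bar\partial q)\,g_S\,dm_2
\]
for all polynomials $p,q$ in $\zeta,\bar\zeta$, with any ordering of the factors $S$ and $S^*$.
\end{theorem}

In particular $\pi\tr[S^*,S]=\int g_S\,dm_2$. Applied to $[S_z^*,S_z(S_z^*S_z)^{n-1}]$, the formula gives
\[
\tr\big((S_z^*S_z)^n-(S_zS_z^*)^n\big)=\frac n\pi\int|\zeta-z|^{2n-2}g_S(\zeta)\,dm_2(\zeta).
\]
Summing Neumann series for large $s$, and then using analyticity in $s>0$, we get
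\[
s\tr\big((S_zS_z^*+s)^{-1}-(S_z^*S_z+s)^{-1}\big)=\frac1\pi\int\frac{s\,g_S(\zeta)}{(|\zeta-z|^2+s)^2}\,dm_2(\zeta).
\]
The kernel on the right is a radially decreasing approximate identity. So for every finite measure $\mu$ on $\CC$,
\begin{equation}\label{ai}
\lim_{s\downarrow0}\int\frac{s\,d\mu(\zeta)}{(|\zeta-z|^2+s)^2}=\pi\frac{d\mu}{dm_2}(z)\quad\text{for a.e. }z,
\end{equation}
where $d\mu/dm_2$ is the density of the absolutely continuous part. Consequently,
\begin{equation}\label{g}
g_S(z)=\lim_{s\downarrow0}s\tr\big((S_zS_z^*+s)^{-1}-(S_z^*S_z+s)^{-1}\big)\quad\text{for a.e. }z.
\end{equation}

We shall need further limits of this kind. They come from potential theory in $\CC^2=\mathbb R^4$. Put
\[
\cL=\partial_z\partial_{\bar z}+\partial_s+s\partial_s^2,
\]
so that the Laplacian of $V(z,|w|^2)$ is $4(\cL V)(z,|w|^2)$. The following lemma is modelled on Littlewood's theorem on radial limits of subharmonic functions.

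\begin{lemma}\label{pot}
Let $V\ge0$ be a smooth function on $\CC\times(0,\infty)$ that is convex and nonincreasing in $s$. Suppose that $\cL V\le0$ and that $(|z|^2+s)V(z,s)\to M<\infty$ as $|z|^2+s\to\infty$. Put $u=-s\,\partial_sV$. Then $\int u(z,s)\,dm_2(z)\le\pi M$ for all $s>0$. Moreover, $u(z,0+)$ exists for a.e. $z$, and its integral is at most $\pi M$.
\end{lemma}

\begin{proof}
The function $V(z,|w|^2)$ is nonnegative and superharmonic off the plane $\{w=0\}$, which is polar in $\mathbb R^4$. It therefore extends superharmonically to $\mathbb R^4$. Since it tends to zero at infinity, the Riesz decomposition theorem gives a positive measure $\mu$ with
\[
V(z,|w|^2)=\int\frac{d\mu(\zeta,\omega)}{|z-\zeta|^2+|w-\omega|^2};
\]
see \cite[Chapters 4 and 5]{AG} for these facts. By Fatou's lemma, $\mu(\CC^2)\le M$. Write $d=|z-\zeta|$ and $r=|\omega|$. Averaging over the argument of $w$ gives
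\[
V(z,s)=\int k_s\,d\mu,\qquad
k_s=\big[(d^2+(\sqrt s-r)^2)(d^2+(\sqrt s+r)^2)\big]^{-1/2}.
\]

Let $1<\lambda\le4$ and $s\le t\le4s$. Outside the region $\{d\le r,\ \sqrt s/2\le r\le4\sqrt s\}$, both factors in $k_t$ are comparable to $d^2+s+r^2$. There we have
\[
|\partial_tk_t|=|d^2+t-r^2|\,k_t^3\le C(d^2+s+r^2)^{-2}.
\]
Inside the region, $k_t\le1/(dr)$. Thus, with an absolute constant $C$,
\begin{equation}\label{ker}
|k_s-k_{\lambda s}|\le\frac{Cs}{(d^2+s+r^2)^2}+\frac{\chi_{\{d\le r,\ 0<r\le4\sqrt s\}}}{dr}.
\end{equation}
The integral of the right side in $z$ is at most $(C+2)\pi$, so Fubini's theorem applies. As a function of $d^2$, the kernel $k_s$ has the primitive $\log(d^2+s+r^2+k_s^{-1})$. Hence
\[
\int(k_s-k_{\lambda s})\,dm_2(z)=\pi\log\frac{\max\{\lambda s,r^2\}}{\max\{s,r^2\}}\le\pi\log\lambda.
\]
It follows that $\int(V(z,s)-V(z,\lambda s))\,dm_2\le\pi M\log\lambda$. Dividing by $\log\lambda$ and applying Fatou's lemma as $\lambda\downarrow1$ proves the first assertion.

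We next let $s\downarrow0$ in $V(z,s)-V(z,\lambda s)$. By \eqref{ai}, the contribution of $\mu|_{\{r=0\}}$ tends a.e. to $\alpha(z)\log\lambda$, where $\alpha$ is $\pi$ times the density of that measure.

The contribution of $\mu|_{\{r>0\}}$ tends to zero a.e., as we check for each term of \eqref{ker}. For the first term, the integral over $\{r>\delta\}$ tends to zero for each $\delta>0$. By \eqref{ai}, the upper limit of the integral over $\{0<r\le\delta\}$ is bounded a.e. by a function of $z$ with integral at most $C\pi\mu(0<r\le\delta)$, and this tends to zero with $\delta$. The $\mu$-integral of the second term decreases as $s\downarrow0$, and its integral in $z$ is $2\pi\mu(0<r\le4\sqrt s)$, which tends to zero.

Thus, for a.e. $z$, we have $V(z,s)-V(z,\lambda s)\to\alpha(z)\log\lambda$ for every $\lambda\in(1,4]$. By convexity,
\[
\frac{V(z,s)-V(z,\lambda s)}{\lambda-1}\le u(z,s)\le\frac{V(z,s/\lambda)-V(z,s)}{1-1/\lambda}.
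\]
Letting $s\downarrow0$ and then $\lambda\downarrow1$ gives $u(z,0+)=\alpha(z)$. The last assertion follows from Fatou's lemma.
\end{proof}

Let $[S^*,S]=D_+-D_-$ be the decomposition into positive and negative parts. Write $D_+=\sum_{j\ge1}e_j\otimes e_j$ with $\sum_j\|e_j\|^2<\infty$, where zero vectors are allowed. Define
\begin{align*}
A_z&=S_z^*S_z+D_-=S_zS_z^*+D_+,& G&=(A_z+s)^{-1},\\
B_{z,n}&=S_zS_z^*+\sum_{j\le n}e_j\otimes e_j,& G_n&=(B_{z,n}+s)^{-1},\qquad n\ge0.
\end{align*}
Then $G_0\ge G_1\ge\dots\ge G$. A vector in $\ker A_z$ is annihilated by $S_z$ and $S_z^*$, so these kernels are mutually orthogonal. Hence $A_z$ is injective for all but countably many $z$.

The computation in the next proof is an infinite-dimensional version of Green's function identities from the ADHM construction of instantons; see \cite{CG}.

\begin{lemma}\label{lim}
The following statements hold.
\begin{itemize}
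\item[(i)] If $L\in\BH$ is Hilbert--Schmidt, then $\int s\|GL\|_2^2\,dm_2\le\pi\|L\|_2^2$ for all $s>0$. The limit $\rho_L(z)=\lim_{s\downarrow0}s\|GL\|_2^2$ exists a.e., and $\int\rho_L\,dm_2\le\pi\|L\|_2^2$.
\item[(ii)] For a.e. $z$, the limits $\tau_n(z)=\lim_{s\downarrow0}s\tr(G_n-G)$ exist, are finite, and decrease to $0$ as $n\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\partial_zG=GS_z^*G$, $\partial_{\bar z}G=GS_zG$ and $\partial_sG=-G^2$. Hence
\[
\cL G=G\big(S_zGS_z^*+S_z^*GS_z-2I+2sG\big)G.
\]
Put $R_+=(S_zS_z^*+s)^{-1}-G\ge0$ and $R_-=(S_z^*S_z+s)^{-1}-G\ge0$. Then
\[
S_z(G+R_-)S_z^*=I-s(G+R_+),\qquad S_z^*(G+R_+)S_z=I-s(G+R_-).
\]
Substituting these identities, we find
\begin{equation}\label{LG}
\cL G=-G\big(sR_++sR_-+S_z^*R_+S_z+S_zR_-S_z^*\big)G\le0.
\end{equation}
Also, $(|z|^2+s)G\to I$ in norm as $|z|^2+s\to\infty$.

(i) Apply Lemma \ref{pot} to $V=\tr(L^*GL)$.

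(ii) Fix $n$. Let $J:\ell^2\to\cH$ send the $j$-th basis vector to $e_{n+j}$, so that $JJ^*=A_z-B_{z,n}$. Put $\Theta=I-J^*GJ$. The resolvent identity gives
\[
\Theta^{-1}=I+J^*G_nJ\ge I,\qquad GJ\Theta^{-1}J^*G=G_n-G\le R_+.
\]
The derivatives of $\Theta$ are $\Theta_s=J^*G^2J$, $\Theta_z=-J^*GS_z^*GJ$ and $\Theta_{\bar z}=\Theta_z^*$. By \eqref{LG},
\[
\cL\Theta\ge J^*G(sR_++S_z^*R_+S_z)GJ\ge s\,\Theta_s\Theta^{-1}\Theta_s+\Theta_z\Theta^{-1}\Theta_{\bar z}.
\]
The function $I-\Theta$ is smooth in trace norm. Hence $V=-\log\det\Theta\ge0$ is smooth, and
\[
-\cL V=\tr\Big(\Theta^{-1}\big(\cL\Theta-s\,\Theta_s\Theta^{-1}\Theta_s-\Theta_z\Theta^{-1}\Theta_{\bar z}\big)\Big)\ge0.
\]
Furthermore,
\[
-\partial_sV=\tr(G_n-G)\ge0,\qquad\partial_s^2V=\tr\big((G_n-G)(G_n+G)\big)\ge0.
\]
Lemma \ref{pot} applies with $M=\sum_{j>n}\|e_j\|^2$. So $\tau_n$ exists a.e. and $\int\tau_n\,dm_2\to0$. The sequence $\tau_n$ is nonnegative and nonincreasing, and therefore tends to zero a.e.
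\end{proof}

The next lemma shows that such limits determine the codimension of one operator range in another.

\begin{lemma}\label{range}
Let $0\le B\le C$ in $\BH$, let $0<\theta<1$, and put $R(s)=(B+s)^{-1}-(C+s)^{-1}$. Then $\ran B^{\theta/2}\subseteq\ran C^{\theta/2}$.
\begin{itemize}
\item[(i)] If $\limsup_{s\downarrow0}s\|R(s)\|<1-\theta$, the two ranges are equal.
\item[(ii)] If $C=B+e\otimes e$ and $\liminf_{s\downarrow0}s\|R(s)\|>1-\theta$, the first range has codimension one in the second.
\end{itemize}
\end{lemma}

\begin{proof}
Put $H=(C+s)^{-1}$. By the spectral theorem, $y\in\ran C^{\theta/2}$ if and only if $\int_0^1s^{-\theta}\langle Hy,y\rangle\,ds<\infty$, and likewise for $B$. Since $R\ge0$, this proves the inclusion. Fix $y\in\ran C^{\theta/2}$ and let $f(s)=\langle R(s)y,y\rangle$. Then
\begin{equation}\label{crit}
y\in\ran B^{\theta/2}\quad\Longleftrightarrow\quad\int_0^1s^{-\theta}f(s)\,ds<\infty.
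\end{equation}

(i) For every $\varepsilon>0$,
\[
-sf'=s\|Ry\|^2+2s\re\langle Ry,Hy\rangle\le(1+\varepsilon)s\|R\|f+\varepsilon^{-1}\langle Hy,y\rangle.
\]
Choose $\varepsilon$, $s_0$ and $\beta<1-\theta$ with $(1+\varepsilon)s\|R\|\le\beta$ on $(0,s_0]$. Multiply by $s^{-\theta}$ and integrate by parts over $[\delta,s_0]$. Discarding the nonnegative boundary term at $\delta$, we obtain
\[
(1-\theta-\beta)\int_\delta^{s_0}s^{-\theta}f\,ds\le s_0^{1-\theta}f(s_0)+\frac1\varepsilon\int_0^{s_0}s^{-\theta}\langle Hy,y\rangle\,ds.
\]
Now let $\delta\downarrow0$ and use \eqref{crit}.

(ii) Put $d(s)=1+\langle(B+s)^{-1}e,e\rangle$. Then
\[
R=d\cdot He\otimes He,\qquad\|R\|=-\frac{d'}d\le\frac1s,\qquad\langle He,e\rangle=1-\frac1d.
\]
Let $\psi(s)=\langle Hy,e\rangle$ and $\omega(s)=s^{1-\theta}d(s)$. The integral in \eqref{crit} equals $\int_0^1\omega|\psi|^2\,ds/s$. Since
\[
d\,|s\psi'|^2\le s^2\|R\|\,\|Hy\|^2\le\langle Hy,y\rangle,
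\]
the function $\omega^{1/2}s\psi'$ belongs to $L^2((0,1),ds/s)$.

By hypothesis there are $\gamma>0$ and $s_0\in(0,1)$ such that $\omega(s)/\omega(t)\le(t/s)^{2\gamma}$ for $0<t\le s\le s_0$. Hence
\[
\omega(s)^{1/2}\int_0^s|\psi'(t)|\,dt\le\int_0^s\Big(\frac ts\Big)^\gamma\omega(t)^{1/2}|t\psi'(t)|\,\frac{dt}t,\qquad s\le s_0.
\]
The right side is finite, so $\psi(0+)$ exists. By Young's inequality on the multiplicative group $(0,\infty)$, the right side belongs to $L^2((0,s_0),ds/s)$. The same is then true of $\omega^{1/2}(\psi-\psi(0+))$. As $\omega(s)\to\infty$ for $s\downarrow0$, \eqref{crit} shows that $\ran B^{\theta/2}$ is the kernel of the linear functional $y\mapsto\psi(0+)$ on $\ran C^{\theta/2}$.

This functional is not zero. Indeed, $\langle He,e\rangle=1-1/d$ is bounded and tends to $1$, so $e\in\ran C^{\theta/2}$ and the functional equals $1$ at $e$.
\end{proof}

For $k\in\mathbb Z$, let $Q_k=Q_k(z)$ be the spectral projection of $A_z$ for the interval $(4^{-k-1},4^{-k}]$. It vanishes when $4^{-k-1}\ge\|A_z\|$. For every Hilbert--Schmidt operator $L$,
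\begin{equation}\label{Q}
\|Q_kL\|_2^2\le4^{1-k}\,s\|GL\|_2^2,\qquad\text{where }s=4^{-k}.
\end{equation}

\begin{lemma}\label{rel}
For a.e. $z$ and every $\theta\in(0,1)$ there is a compact operator $K_{z,\theta}$ with $K=A_z^{\theta/2}K_{z,\theta}A_z^{(1-\theta)/2}$.
\end{lemma}

\begin{proof}
Choose finite-rank projections $P_n$ such that the operators $L_n=K(I-P_n)$ satisfy $\sum_n\|L_n\|_2^2<\infty$. By Lemma \ref{lim}(i), for a.e. $z$ the limits $\rho_K(z)$ and $\rho_{K^*}(z)$ are finite and $\rho_{L_n}(z)\to0$. Fix such a $z$ for which $A_z$ is injective, so that $\sum_kQ_k=I$.

By \eqref{Q} there is a constant $C$ with $\|Q_kK\|\le C2^{-k}$ and $\|KQ_k\|\le C2^{-k}$ for all $k$. Consider the compact operators
\[
K_{jk}=A_z^{-\theta/2}Q_j\,K\,A_z^{-(1-\theta)/2}Q_k.
\]
With $\gamma=\min\{\theta,1-\theta\}$, they satisfy
\begin{equation}\label{block}
\|K_{jk}\|\le2^{1+j\theta+k(1-\theta)}\|Q_jKQ_k\|\le2C\,2^{-\gamma|j-k|}.
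\end{equation}
Moreover,
\[
2^j\|Q_jKQ_k\|\le C\|P_nQ_k\|+2^j\|Q_jL_n\|.
\]
As $j,k\to\infty$, the upper limit of the right side is at most $2\rho_{L_n}(z)^{1/2}$. Since $n$ is arbitrary, $\|K_{k+l,k}\|\to0$ as $k\to\infty$ for each fixed $l$.

The blocks $K_{k+l,k}$ with $l$ fixed have mutually orthogonal initial spaces and mutually orthogonal ranges. Thus $\sum_kK_{k+l,k}$ is compact, and by \eqref{block} its norm is at most $2C2^{-\gamma|l|}$. The sum of these operators over $l\in\mathbb Z$ converges in norm and is the required $K_{z,\theta}$.
\end{proof}

We can now prove the index formula. Carey and Pincus \cite{CP,CP2} interpreted the principal function by means of generalized indices, including an index for operator ranges. The formula below involves only ordinary Fredholm indices, and these are unaffected by $K$.

\begin{theorem}\label{index}
For a.e. $z\in\CC$ and every $\theta\in(0,1)$ there is a unique $W_{z,\theta}\in\BH$ such that
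\[
S+K-z=A_z^{\theta/2}\,W_{z,\theta}\,A_z^{(1-\theta)/2}.
\]
For a.e. $z$, the operator $W_{z,\theta}$ is Fredholm for all but countably many $\theta$. Its index is a measurable function of $(z,\theta)$, and
\[
g_S(z)=-\int_0^1\ind W_{z,\theta}\,d\theta\quad\text{for a.e. }z.
\]
\end{theorem}

\begin{proof}
Fix $z$ such that $A_z$ is injective, \eqref{g} and the conclusion of Lemma \ref{rel} hold, and Lemma \ref{lim}(ii) holds both for $(S,z)$ and for $(S^*,\bar z)$. Uniqueness follows from the injectivity of $A_z$.

Since $G_{j-1}-G_j$ is positive and has rank at most one, the numbers
\[
\alpha_j=\tau_{j-1}(z)-\tau_j(z)=\lim_{s\downarrow0}s\|G_{j-1}-G_j\|
\]
lie in $[0,1]$, and $\sum_j\alpha_j=\tau_0(z)$. Suppose that $1-\theta$ is none of the $\alpha_j$. For large $n$ we have $\tau_n(z)<1-\theta$, and Lemma \ref{range}(i) gives $\ran B_{z,n}^{\theta/2}=\ran A_z^{\theta/2}$. Apply Lemma \ref{range} to each pair $B_{z,j-1}\le B_{z,j}$ with $j\le n$. It follows that $\ran|S_z^*|^\theta$ has finite codimension
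\[
n_+(\theta)=\#\{j:\alpha_j>1-\theta\}
\]
in $\ran A_z^{\theta/2}$.

The pair $(S^*,\bar z)$ gives the same operator $A_z$ and a corresponding sequence $\beta_j\in[0,1]$. If $\theta$ is none of the $\beta_j$, then $\ran|S_z|^{1-\theta}$ has finite codimension $n_-(\theta)=\#\{j:\beta_j>\theta\}$ in $\ran A_z^{(1-\theta)/2}$. By \eqref{g},
\begin{equation}\label{sum}
g_S(z)=\sum_j\alpha_j-\sum_j\beta_j=\int_0^1\big(n_+(\theta)-n_-(\theta)\big)\,d\theta.
\end{equation}

For every $\theta$, the range inclusions and the closed graph theorem show that
\[
Y_+=A_z^{-\theta/2}|S_z^*|^\theta,\qquad Y_-=A_z^{-(1-\theta)/2}|S_z|^{1-\theta}
\]
are bounded. Their kernels are $\ker S_z^*$ and $\ker S_z$. If $S_z=U|S_z|$ is the polar decomposition, then
\[
S_z=|S_z^*|^\theta U|S_z|^{1-\theta}=A_z^{\theta/2}\,Y_+UY_-^*\,A_z^{(1-\theta)/2}.
\]
Thus $W_{z,\theta}=Y_+UY_-^*+K_{z,\theta}$.

For nonexceptional $\theta$, the ranges of $Y_\pm$ have finite codimensions $n_\pm(\theta)$ and are therefore closed. So $Y_-^*$ maps $\cH$ onto $(\ker S_z)^\perp$ with a kernel of dimension $n_-(\theta)$. Next, $U$ maps $(\ker S_z)^\perp$ unitarily onto $(\ker S_z^*)^\perp$. Finally, $Y_+$ maps the latter space injectively onto a subspace of codimension $n_+(\theta)$. Since $K_{z,\theta}$ is compact, $W_{z,\theta}$ is Fredholm of index $n_-(\theta)-n_+(\theta)$. This is measurable in $(z,\theta)$ because the $\alpha_j$ and $\beta_j$ are measurable in $z$, and \eqref{sum} gives the formula.
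\end{proof}

Where the index is negative, the cokernels of $W_{z,\theta}$ provide generalized eigenvectors of $(S+K)^*$. We assemble these into an intertwiner.

\begin{proposition}\label{gamma}
If $g_S>0$ on a set of positive area, then there are a bounded Borel set $F\subset\CC$ and a nonzero compact operator $\Gamma:\cH\to L^2(F,m_2)$ with $\Gamma(S+K)=M_z\Gamma$.
\end{proposition}

\begin{proof}
By Theorem \ref{index} and Fubini's theorem, there are $\theta\in(0,1)$ and a bounded Borel set $F$ of positive area such that, for $z\in F$, the operator $A_z$ is injective and $W_{z,\theta}$ is Fredholm of negative index. For $z\in F$ the bounded operator
\[
Z_z=A_z^{-\theta/2}(S+K-z)=W_{z,\theta}A_z^{(1-\theta)/2}
\]
does not have dense range. It is the strong limit of $(A_z+1/n)^{-\theta/2}(S+K-z)$, so it depends measurably on $z$. So does the nonzero projection $\Pi_z$ onto $\ker Z_z^*$, which is the strong limit of $(I+nZ_zZ_z^*)^{-1}$. By separability there is a unit vector $v$ such that $\xi(z)=\Pi_zv$ is nonzero on a subset of $F$ of positive area.

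Choose $k_0$ with $Q_k(z)=0$ for all $z\in F$ and $k<k_0$. For $k\ge k_0$ put
\[
(\Gamma_kx)(z)=\langle A_z^{-\theta/2}Q_k(z)x,\xi(z)\rangle,\qquad z\in F.
\]
This operator pairs $x$ with a bounded measurable vector function on a set of finite measure, so it is Hilbert--Schmidt. By \eqref{Q} and Lemma \ref{lim}(i), applied to an operator of rank one,
\[
\|\Gamma_kx\|^2\le\int_F\|A_z^{-\theta/2}Q_k(z)x\|^2\,dm_2(z)\le16\pi\,4^{-k(1-\theta)}\|x\|^2.
\]
Hence $\Gamma=\sum_{k\ge k_0}\Gamma_k$ converges in norm and is compact. The same estimate shows that, for each fixed $x$ and a.e. $z\in F$,
\[
x\in\ran A_z^{\theta/2},\qquad(\Gamma x)(z)=\langle A_z^{-\theta/2}x,\xi(z)\rangle.
\]
Consequently,
\[
(\Gamma(S+K)x)(z)-z(\Gamma x)(z)=\langle Z_zx,\xi(z)\rangle=0\quad\text{a.e. on }F.
\]

Suppose that $\Gamma=0$. For $y\in\cH$, the vector
\[
A_zy=A_0y-zS^*y-\bar zSy+|z|^2y
\]
is a linear combination of four vectors that do not depend on $z$. Therefore $\langle A_z^{1-\theta/2}y,\xi(z)\rangle=0$ for a.e. $z\in F$. Let $y$ run through a countable dense set. Since $A_z^{1-\theta/2}$ has dense range, we get $\xi=0$ a.e., a contradiction.
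\end{proof}

\begin{theorem}\label{an}
Let $S$ be almost normal with $g_S\ne0$ in $L^1(m_2)$, and let $K$ be Hilbert--Schmidt. Then $S+K$ is intransitive. More generally, $T\in\BH$ is intransitive if $p(T)=S+K$ for some nonconstant polynomial $p$. The condition on $g_S$ holds whenever $\tr[S^*,S]\ne0$.
\end{theorem}

\begin{proof}
If $g_S>0$ on a set of positive area, combine Proposition \ref{gamma} with Corollary \ref{roots}. Otherwise $g_S<0$ on a set of positive area. By \eqref{g}, $g_{S^*}(z)=-g_S(\bar z)$, and $S^*+K^*$ is a nonconstant polynomial in $T^*$. The first case shows that $T^*$ is intransitive, and hence so is $T$. The last assertion follows from $\pi\tr[S^*,S]=\int g_S\,dm_2$.
\end{proof}

\begin{example}
Let $T_\varphi$ be the Toeplitz operator on the Hardy space $H^2$ with a bounded symbol satisfying $\sum_{n\in\mathbb Z}|n||\widehat\varphi(n)|^2<\infty$. The Hankel operators $H_\varphi$ and $H_{\bar\varphi}$ are then Hilbert--Schmidt, and
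\[
[T_\varphi^*,T_\varphi]=H_{\bar\varphi}^*H_{\bar\varphi}-H_\varphi^*H_\varphi
\]
has trace $\sum_{n\in\mathbb Z}n|\widehat\varphi(n)|^2$. If this sum is not zero, then $T_\varphi+K$ is intransitive for every Hilbert--Schmidt $K$. The symbol need not be continuous.
\end{example}

\section{Paranormal operators and their roots}

We use the operator Fej\'er--Riesz theorem of Rosenblum in degree one.

\begin{theorem}[{\cite{Ros}; see also \cite[Theorem 2.1]{DR}}]\label{fr}
Let $Q(\zeta)=C_{-1}\bar\zeta+C_0+C_1\zeta$ have coefficients in $\BH$ and satisfy $Q(\zeta)\ge0$ for $|\zeta|=1$. Then there are $F_0,F_1\in\BH$ with $Q(\zeta)=(F_0+\zeta F_1)^*(F_0+\zeta F_1)$ for $|\zeta|=1$.
\end{theorem}

We apply it to the quadratic polynomial by which Ando \cite{Ando} characterized paranormality.

\begin{proposition}\label{dec}
Every paranormal operator $R\in\BH$ can be written as $R=S+K$ with
\[
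K^*K\le S^*S-SS^*.
\]
In particular, $S$ is hyponormal.
\end{proposition}

\begin{proof}
For real $t$ put $\Phi(t)=R^{*2}R^2-2tR^*R+t^2I$. Paranormality says that the discriminant of the quadratic $\langle\Phi(t)x,x\rangle$ is nonpositive for every $x$. Hence $\Phi(t)\ge0$.

With $\zeta=(t-i)/(t+i)$, each of $1/(1+t^2)$, $t/(1+t^2)$ and $t^2/(1+t^2)$ is a linear combination of $1$, $\zeta$ and $\bar\zeta$. So Theorem \ref{fr} applies to $\Phi(t)/(1+t^2)$. Writing $(t+i)F_0+(t-i)F_1=tV-B$, we obtain
\[
\Phi(t)=(tV-B)^*(tV-B),\qquad t\in\mathbb R.
\]
A comparison of coefficients gives
\[
V^*V=I,\qquad V^*B+B^*V=2R^*R,\qquad B^*B=R^{*2}R^2.
\]
By the last identity, $B=UR^2$ for a contraction $U$. Define $S$ by $S^*=V^*UR$. Then $SS^*\le R^*R$. Also $S^*R=V^*B$, so $S^*R+R^*S=2R^*R$. For $K=R-S$ it follows that
\[
K^*K=R^*R-(S^*R+R^*S)+S^*S=S^*S-R^*R\le S^*S-SS^*.\qedhere
\]
\end{proof}

The next lemma adapts Voiculescu's proof \cite{Voi} of the Berger--Shaw theorem \cite{BS}. Part (i) is a special case of his results, and we include its short proof.

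\begin{lemma}\label{bs}
Let $T\in\BH$ have a cyclic vector, let $p$ be a polynomial, and suppose that $p(T)=S+K$ with $S$ hyponormal.
\begin{itemize}
\item[(i)] If $K$ is Hilbert--Schmidt, then $S$ is almost normal.
\item[(ii)] If $K^*K\le[S^*,S]$, then $K$ is Hilbert--Schmidt.
\end{itemize}
\end{lemma}

\begin{proof}
Put $R=p(T)$, $d=\deg p$ and $D=[S^*,S]\ge0$. Let $v$ be cyclic for $T$, and let $P=P_n$ be the projection onto the span of $v,Tv,\dots,T^nv$. Then $P_n$ increases strongly to $I$, and $P^\perp RP$ has rank at most $d$. Moreover,
\begin{equation}\label{trace}
\tr(PDP)=\|P^\perp SP\|_2^2-\|PSP^\perp\|_2^2\le\|P^\perp RP-P^\perp KP\|_2^2.
\end{equation}

(i) The right side of \eqref{trace} is at most $(\sqrt d\,\|R\|+\|K\|_2)^2$. Letting $n\to\infty$ gives $\tr D<\infty$.

(ii) The trace norm of $P^\perp RP$ is at most $d\|R\|$. Expanding the square in \eqref{trace}, we get
\begin{align*}
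\|PKP\|_2^2+\|P^\perp KP\|_2^2&=\tr(PK^*KP)\le\tr(PDP)\\
&\le d\|R\|^2+2d\|R\|\|K\|+\|P^\perp KP\|_2^2.
\end{align*}
The finite term $\|P^\perp KP\|_2^2$ cancels. Thus $\|P_nKP_n\|_2$ is bounded in $n$, and $K$ is Hilbert--Schmidt.
\end{proof}

This settles Question \ref{q2}.

\begin{theorem}\label{hyp}
Let $S$ be hyponormal and not normal, and let $K$ be Hilbert--Schmidt. Then $S+K$ is intransitive. More generally, $T\in\BH$ is intransitive if $p(T)=S+K$ for some nonconstant polynomial $p$.
\end{theorem}

\begin{proof}
An operator with no cyclic vector is intransitive, so assume that $T$ has one. By Lemma \ref{bs}(i), $S$ is almost normal. Its self-commutator is positive and nonzero, so $\tr[S^*,S]>0$. Theorem \ref{an} applies.
\end{proof}

\begin{remark}
If $S$ is normal, then $g_S=0$ and Proposition \ref{gamma} gives no intertwiner. We do not know whether every Hilbert--Schmidt perturbation of a normal operator is intransitive. Thus Theorem \ref{hyp} extends Theorem \ref{gjwz} for non-normal $S$ only. This causes no difficulty for paranormal operators, because in Proposition \ref{dec} the normality of $S$ forces $K=0$.
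\end{remark}

We finish with the answer to Question \ref{q1}.

\begin{theorem}\label{main}
Let $T\in\BH$, and suppose that $p(T)$ is paranormal for some nonconstant polynomial $p$. Then $T$ has a nontrivial closed invariant subspace. In particular, this is true of every paranormal operator and of every $n$-th root of a paranormal operator.
\end{theorem}

\begin{proof}
We may assume that $T$ has a cyclic vector. Write $p(T)=S+K$ as in Proposition \ref{dec}. By Lemma \ref{bs}(ii), $K$ is Hilbert--Schmidt. If $S$ is not normal, then $T$ is intransitive by Theorem \ref{hyp}.

If $S$ is normal, then $K=0$ and $p(T)$ is normal. When $p(T)$ is not a scalar, it has a nontrivial spectral projection, and this commutes with $T$ by Fuglede's theorem. When $p(T)$ is a scalar, $T$ is algebraic and so has an eigenvector. In both cases $T$ is intransitive.
\end{proof}

\end{document}
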